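\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cone}{\operatorname{cone}}

\title{Regularly slice does not imply decomposably slice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct infinitely many Legendrian knots that bound regular Lagrangian disks but have no decomposable filling. This disproves the Lagrangian slice-ribbon conjecture, and shows that the stabilization cannot be removed from Breen's theorem that regularly slice knots are once-stably decomposably slice. We also construct a decomposably slice knot that is not strongly decomposably slice, and we show that one stabilization suffices for every regular cobordism between knots.
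\end{abstract}

\tableofcontents

\section{Introduction}

A Legendrian knot in $(S^3,\xi_{\mathrm{st}})$ can be slice in four senses, each implying the next:
\[
\{\text{strongly decomposable}\}\Rightarrow\{\text{decomposable}\}\Rightarrow\{\text{regular}\}\Rightarrow\{\text{Lagrangian slice}\}.
\]
Breen, Roy, and Wang \cite{BRW} recently proved that the last implication is an equivalence. The goal of this paper is to show that the other two are strict, and to determine how many stabilizations separate regularity from decomposability.

\subsection{Regular and decomposable cobordisms}

A Lagrangian cobordism is \emph{decomposable} if it is built from Legendrian isotopies, births of max-tb unknots, and ambient surgeries \cite{EHK}. It is \emph{regular} if it is tangent to the Liouville field after a Weinstein homotopy \cite{EGL}. Conway, Etnyre, and Tosun \cite{CET} showed that decomposable cobordisms are regular, and Breen proved a partial converse. Let $U$ be the max-tb unknot and let $S_\pm$ denote stabilization.

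\begin{theorem}[{\cite[Theorem 1.4]{Bre}}]\label{thm:breen}
If $\Lambda$ is regularly slice, there is a strongly decomposable concordance from $S_\pm(U)$ to $S_\pm(\Lambda)$.
\end{theorem}

Breen asked whether the stabilization is needed, and proposed that it is not \cite[Question 1.3, Problem 1.5]{Bre}.

\begin{question}\label{q:main}
Is every regularly slice knot decomposably slice?
\end{question}

After \cite{BRW}, this is the remaining half of the \emph{Lagrangian slice-ribbon conjecture}; see also \cite{BZ}. Several non-decomposable cobordisms with nonempty negative end are known \cite{DRG,Gol,Gua}. The work closest to ours is that of Casals \cite{Cas}. He showed that decomposable concordances induce closed immersions of moduli of sheaves, and deduced that two regular concordances are not decomposable. One is the concordance of Cornwell, Ng, and Sivek \cite{CNS} starting at the trefoil, and the other starts at the Hopf link. Those results concern particular cobordisms. A negative answer to Question~\ref{q:main} requires an obstruction that applies to disks and excludes all decomposable fillings of a knot at once.

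\subsection{Main results}

\subsubsection{Regularly slice does not imply decomposably slice}

\begin{theorem}\label{thm:main}
The Legendrian knot $K$ of Figure~\ref{fig:K} is regularly slice and has no decomposable filling. The same holds for the connected sums $K\#\cdots\#K$, which have pairwise distinct smooth knot types.
\end{theorem}

In particular, there is a regular concordance from $U$ to $K$ but no decomposable cobordism. This gives negative answers to Questions 1.2 and 1.3 of \cite{Bre}, and disproves the statements proposed in Problems 1.5 and 1.6 there.

The obstruction comes from the Chekanov--Eliashberg DGA $\A(\Lambda)$ over $\F$. A \emph{test algebra} is a $\Z$-graded DGA $B$ over $\F$ that has an augmentation $\eta:B\to\F$ and satisfies $H_0(B)=\F$ and $H_1(B)=0$.

\begin{theorem}\label{thm:obs}
Let $\Lambda$ be a decomposably slice knot with at most one graded normal ruling. Then every DGA map from $\A(\Lambda)$ to a test algebra induces zero on $H_d$ for all $d\neq0$.
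\end{theorem}

As in \cite{Cas}, the point is that the function inverted by a pinch move is forced to be constant. Here it is forced by the coefficient algebra $B$. Our test algebra is noncommutative and contains an idempotent that is not a cycle, so that no pinch move can detect it.

\subsubsection{Decomposably slice does not imply strongly decomposably slice}

Whether the surgeries in a decomposable cobordism can always be performed simultaneously was left open in \cite[Remark 2.7]{SVW} and, for slice knots, in \cite[\S2.2, \S7.2]{Bre}.

\begin{theorem}\label{thm:strong}
There is a decomposably slice knot that is not strongly decomposably slice.
\end{theorem}

\subsubsection{One stabilization always suffices}

Finally, we extend the decomposability conclusion of Theorem~\ref{thm:breen} to any negative end and any genus. By comparison, Etnyre and Leverson \cite{EL} realize smooth ribbon cobordisms decomposably after sufficiently many stabilizations.

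\begin{theorem}\label{thm:stab}
Suppose there is a regular cobordism of genus $g$ from a knot $\Lambda_-$ to a knot $\Lambda_+$. Then, for either sign, there is a decomposable cobordism of genus $g$ from $S_\pm(\Lambda_-)$ to $S_\pm(\Lambda_+)$.
\end{theorem}

By Theorem~\ref{thm:main}, one stabilization is optimal, even for concordances from $U$.

\begin{remark}
These results are about Legendrian isotopy classes, as is Question~\ref{q:main}. We do not know whether the smooth knot type of $K$ has another Legendrian representative that is decomposably slice.
\end{remark}

\subsection{Organization}

Section~\ref{sec:back} contains background, and Section~\ref{sec:obs} proves Theorem~\ref{thm:obs}. Theorems~\ref{thm:main}, \ref{thm:strong}, and~\ref{thm:stab} are proved in Sections~\ref{sec:main}, \ref{sec:strong}, and~\ref{sec:stab}. The last section is independent of the algebra.

\medskip\noindent\textbf{Conventions.} Cobordisms are oriented. Fronts are generic and are read from left to right, and strands are listed from top to bottom. Algebras are unital, have characteristic $2$, and have differential of degree $-1$. ``Graded'' means $\Z$-graded.

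\section{Background}\label{sec:back}

\subsection{Decomposable and regular disks}

After an isotopy, an ambient surgery is the reverse of a \emph{pinch}, which replaces two adjacent strands of a front by a right cusp followed by a left cusp. A knot is \emph{strongly decomposably slice} if it bounds a decomposable disk obtained from a max-tb unlink by simultaneous surgeries along disjoint arcs. In that case it has a front with disjoint pinch sites such that pinching at all of them gives a front of that unlink.

A filling $L$ of a knot satisfies $\mathrm{tb}=-\chi(L)$ \cite{Cha}, so every filling of a Lagrangian slice knot is a disk. In a decomposable disk, each surgery joins two different components of the surface built so far. We can therefore choose integer Maslov potentials on the newborn unknots that are carried consistently through all the moves. We call a decomposable filling with such potentials \emph{graded}.

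The \emph{$n$-copy} of a Legendrian arc consists of $n$ small vertical translates of its front. The $n$-copy of a right cusp starts with strands $s_1,\dots,s_n,s_1',\dots,s_n'$. It crosses $s_i'$ with $s_j$ for all $i<j$, reaching the \emph{shuffled order} $s_1,s_1',\dots,s_n,s_n'$, and then joins each $s_i$ to $s_i'$. The $n$-copy of a left cusp is the mirror image.

We use two facts about Weinstein diagrams.
\begin{itemize}
\item[(W1)] Take a diagram for the standard $B^4$, and a knot disjoint from the $2$-handle attaching link. If the knot is a max-tb unknot in the boundary of the $1$-handlebody, then it is regularly slice in $S^3$ \cite[Theorem 1.10]{CET}.
\item[(W2)] Take a diagram with one $1$-handle, and one $2$-handle whose attaching knot $\Theta$ passes over it once. Let $\Lambda$ pass over the $1$-handle in $n$ strands directly below $\Theta$. Sliding these strands over $\Theta$ and canceling the handles \cite{DG} turns $\Lambda$ into the following link. Form the union of $\Lambda$ and the $n$-copy of $\Theta$, cut the $2n$ strands at the $1$-handle, and close them with the $n$-copy of a right cusp and the $n$-copy of a left cusp. See \cite[\S6.2]{Bre}.
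\end{itemize}

\subsection{Normal rulings}

A graded normal ruling pairs the strands over each generic vertical line. In each pair, the potential of the upper strand exceeds that of the lower strand by one. The two strands at a cusp are paired. The pairing follows the strands except at \emph{switches}, which are crossings of degree $0$ satisfying a normality condition on the two pairs involved.

The number $\rho(\Lambda)$ of graded normal rulings is an isotopy invariant of a link with Maslov potential \cite{CP}. A birth does not change it. If $\Lambda_-$ is a pinch of $\Lambda_+$, the rulings of $\Lambda_-$ correspond exactly to the rulings of $\Lambda_+$ that pair the two pinched strands.

\subsection{The Chekanov--Eliashberg DGA}

Let $B$ be a DGA, and consider strands with potentials $\mu_1,\dots,\mu_n$. A \emph{complex} on these strands is a strictly upper triangular matrix $P$ over $B$ with
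\[
|P_{ij}|=\mu_i-\mu_j-1,\qquad \partial P=P^2.
\]
A \emph{gauge transformation} is an upper unitriangular matrix $G$ with $|G_{ij}|=\mu_i-\mu_j$. It carries $P$ to the \emph{equivalent} complex $P'$ determined by $\partial G=PG+GP'$. Each entry $P_{i,i+1}$ is a cycle, and $G$ changes it by $\partial G_{i,i+1}$. We write $E_{ij}$ for matrix units, and $N$ for the complex on two strands whose only nonzero entry is $1$.

\begin{lemma}\label{lem:cancel}
If $P_{i,i+1}=1$, then $P$ is equivalent to $Q\oplus N$, where $N$ is on strands $i,i+1$ and $Q_{jk}=P_{jk}+P_{j,i+1}P_{ik}$ on the other strands.
\end{lemma}

\begin{proof}
Apply $\bigl(I+\sum_{j<i}P_{j,i+1}E_{ji}\bigr)\bigl(I+\sum_{k>i+1}P_{ik}E_{i+1,k}\bigr)$. This produces $Q$, and it clears row $i$ and column $i+1$ apart from the entry $1$. The equation $\partial P'=(P')^2$ then forces column $i$ and row $i+1$ to vanish.
\end{proof}

The algebra $\A(\Lambda)$ is free on the crossings and right cusps of a front. Its differential is computed together with a \emph{universal complex} $P$ on each generic vertical line, starting from the empty matrix \cite{Ng,Siv}; see \cite[\S3]{Su} for right cusps in arbitrary position.
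\begin{itemize}
\item At a left cusp, replace $P$ by $P\oplus N$.
\item At a crossing $v$ of strands $i,i+1$, set $|v|=\mu_i-\mu_{i+1}$ and $\partial v=P_{i,i+1}$. Apply $I+vE_{i,i+1}$, which makes this entry $0$, and interchange the two strands.
\item At a right cusp $v$ on strands $i,i+1$, set $|v|=1$ and $\partial v=1+P_{i,i+1}$. Apply $I+vE_{i,i+1}$, which makes this entry $1$, and pass to the complex $Q$ of Lemma~\ref{lem:cancel}.
\end{itemize}

Isotopic links have DGAs related by isomorphisms and \emph{stabilizations} $\A\subset\A\langle s,t\rangle$ with $\partial s=t$. These inclusions are quasi-isomorphisms \cite{Che}.

If $\ve:\A(\Lambda)\to\F$ is a graded augmentation, each $\ve(P)$ is equivalent to a unique sum of copies of $N$. The resulting pairings form a graded normal ruling \cite{Bar,CP,Hen}. This ruling pairs adjacent strands $i,i+1$ exactly when $\ve(P_{i,i+1})=1$.

\section{An obstruction to decomposability}\label{sec:obs}

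\subsection{Sequences of complexes}

The following is a version, with DGA coefficients, of the Morse complex sequences of Pushkar and Henry \cite{Hen}.

\begin{definition}
A \emph{$B$-sequence} on a front is a sequence of complexes over $B$, built from left to right as follows. Between singularities we may apply any gauge transformation. At a left cusp we add a summand $N$. At a crossing the entry between the two strands must vanish, and we interchange them. At a right cusp the two strands must form a direct summand $N$, and we delete it.
\end{definition}

\begin{lemma}\label{lem:seq}
A $B$-sequence determines a DGA map $\varphi:\A(\Lambda)\to B$ such that, on each vertical line, $\varphi(P)$ is equivalent to the complex of the sequence. The construction is natural in $B$.
\end{lemma}

\begin{proof}
We define $\varphi$, and a gauge transformation $G$ from $\varphi(P)$ to the given complex, from left to right. A gauge step of the sequence multiplies $G$ on the right. At a left cusp, extend $G$ by the identity.

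At a crossing or right cusp $v$ on strands $i,i+1$, put $\varphi(v)=G_{i,i+1}$. The $(i,i+1)$ entry of the given complex is $0$ or $1$ respectively, so $\partial\varphi(v)=\varphi(\partial v)$. Write $G=(I+\varphi(v)E_{i,i+1})G'$, so that $G'_{i,i+1}=0$.

At a crossing, $G'$ remains upper unitriangular after the interchange, and it is the new $G$. At a right cusp, $G'$ and Lemma~\ref{lem:cancel} give an equivalence $H$ from $\varphi(Q)\oplus N$ to the given complex $Q'\oplus N$. The block $H_0$ of $H$ on the surviving strands satisfies $\partial H_0=\varphi(Q)H_0+H_0Q'$, and it is the new $G$.
\end{proof}

The next lemma is a front version of the known effect of ambient surgery on the DGA \cite{DR,EHK}.

\begin{lemma}\label{lem:pinch}
Let $\Lambda_-$ be obtained from the front $\Lambda_+$ by pinching at $n$ disjoint sites, compatibly with the potentials. Let $c_1,\dots,c_n\in\A(\Lambda_+)$ be the entries of the universal complexes between the pinched strands. Then the $c_j$ are cycles of degree $0$, and
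\[
\A(\Lambda_-)\cong\A':=\A(\Lambda_+)\langle r_1,\dots,r_n\rangle,\qquad \partial r_j=1+c_j.
\]
\end{lemma}

\begin{proof}
The universal complexes of $\Lambda_+$ form an $\A'$-sequence. At the $j$th site, apply $I+r_jE_{i,i+1}$ and then the transformation of Lemma~\ref{lem:cancel}. Pass through the two new cusps, and undo both transformations. This gives an $\A'$-sequence on $\Lambda_-$, hence a map $\varphi:\A(\Lambda_-)\to\A'$.

The two algebras are free on the same symbols, which we order from left to right. On reaching a generator $v$, the matrix $G$ in the proof of Lemma~\ref{lem:seq} has the form $G_0(I+vE_{i,i+1})G_1$. Here $G_0$ involves only earlier generators and $(G_1)_{i,i+1}=0$. Thus $\varphi(v)=v+(G_0)_{i,i+1}$, so $\varphi$ is triangular and hence invertible.
\end{proof}

\subsection{Maps to test algebras}

\begin{proof}[Proof of Theorem~\ref{thm:obs}]
We prove the conclusion for every link $\Lambda_+$ that has a graded decomposable filling and satisfies $\rho(\Lambda_+)\le1$. We induct on the number of moves. For the empty link, $\A=\F$ and there is nothing to prove.

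Let $\Lambda_-$ be the link before the last move. Since $\rho$ is nondecreasing along the moves, $1\le\rho(\Lambda_-)\le\rho(\Lambda_+)\le1$. So the inductive hypothesis applies to $\Lambda_-$. Let $\varphi:\A(\Lambda_+)\to B$ be a map to a test algebra.

\emph{Isotopy.} Precompose $\varphi$ with a quasi-isomorphism $\A(\Lambda_-)\to\A(\Lambda_+)$.

\emph{Birth.} Here $\A(\Lambda_+)=\A(\Lambda_-)\langle r\rangle$, with $|r|=1$ and $\partial r=0$. Since $H_1(B)=0$, the map $\varphi$ extends to $\A(\Lambda_-)\langle s,r\rangle$ with $\partial s=r$. This is a stabilization of $\A(\Lambda_-)$, so the extension induces zero in nonzero degrees. Hence so does $\varphi$.

\emph{Surgery.} Let $c$ be the cycle of Lemma~\ref{lem:pinch}. The unique ruling of $\Lambda_+$ comes from $\Lambda_-$, so it pairs the pinched strands. It is also the ruling of the augmentation $\eta\varphi$. Therefore $\eta\varphi(c)=1$. Since $H_0(B)=\F$, the cycle $1+\varphi(c)$ is a boundary. By Lemma~\ref{lem:pinch}, $\varphi$ factors through $\A(\Lambda_-)$.
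\end{proof}

\section{Regularly slice does not imply decomposably slice}\label{sec:main}

\subsection{The knot}

A \emph{bundle} is a set of consecutive strands. A bundle \emph{clasps} the bundle just below it if it crosses that bundle and then crosses back. A \emph{zigzag} on a strand is a left cusp below it, followed by a right cusp joining it to the upper of the two new strands. This lowers the potential by $2$. A zigzag on a bundle of $n$ strands is the $n$-copy of this tangle.

A \emph{thick strand of level $\ell$} is a bundle of four strands with potentials $\ell+4,\ell+1,\ell+3,\ell$. Thick cusps are $4$-copies of cusps. The front of $K$ is built in ten steps.

\begin{enumerate}
\item[(1)] Start with the $2$-copy of a left cusp, and put a zigzag on the lower two strands. Call the four strands $a_1,a_2,b_1,b_2$, with potentials $4,3,1,0$.
\item[(2)] The strand $b_1$ crosses $a_2$, then crosses $a_1$ twice. The order is now $a_1,b_1,a_2,b_2$.
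\item[(3)] A thick left cusp between $a_1$ and $b_1$ creates $J,J'$, of levels $11,10$.
\item[(4)] $J'$ clasps $(b_1,a_2)$.
\item[(5)] The strand $a_1$ crosses $J$ and $J'$. Two zigzags on the bundle $(J,J')$ lower its levels to $7,6$.
\item[(6)] $J'$ clasps $(a_1,b_1)$.
\item[(7)] Regard $(a_1,b_1,a_2,b_2)$ as a thick strand $V$ of level $0$. A thick left cusp below it creates $W,W'$, of levels $0,-1$, and $V$ crosses $W$. The strands of $W$ take over the names $a_1,b_1,a_2,b_2$.
\item[(8)] $J'$ clasps $(a_1,b_1)$.
\item[(9)] The $2$-copy of a right cusp joins $(a_1,b_1)$ to $(a_2,b_2)$.
\item[(10)] Three zigzags on $(J,J')$ lower its levels to $1,0$. The $8$-copy of a right cusp joins $(J,J')$ to $(V,W')$.
\end{enumerate}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[x=0.54cm,y=0.48cm,every to/.style={out=0,in=180}]
\draw (0,2.5) to (1,3) -- (4.2,3) to (5.1,2) to (6,3) to (7,5) -- (9.4,5) to (10.8,3) -- (14,3) to (15,1.5);
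\draw (0,0.5) to (1,1) to (2,2) -- (3.3,2) to (4.2,1) -- (14,1) to (15,1.5);
\draw (0,2.5) to (1,2) to (2,1) -- (3.3,1) to (4.2,2) to (5.1,3) to (6,2) -- (14,2) to (15,1.5);
\draw (0,0.5) to (1,0) -- (14,0) to (15,1.5);
\draw (17,1.5) to (18,3) -- (21,3) to (22,2.5);
\draw (17,1.5) to (18,2) -- (20,2) to (21,1) to (22,0.5);
\draw (17,1.5) to (18,1) -- (20,1) to (21,2) to (22,2.5);
\draw (17,1.5) to (18,0) -- (21,0) to (22,0.5);
\begin{scope}[line width=1.7pt,blue!60!black]
\draw (6.9,3.5) to (7.7,4) -- (9.4,4) to (10.8,5) -- (23,5) to (26,2);
\draw (6.9,3.5) to (7.6,3) to (8.5,0.5) to (9.4,3) to (10.8,4) -- (12.2,4) to (13.1,1.5) to (14,4) -- (18.1,4) to (19,1.5) to (19.9,4) -- (23,4) to (26,1);
\draw (15,1.5) to (17,-1) -- (23,-1) to (26,2);
\draw (14.3,-1.5) to (15,-1) to (17,1.5);
\draw (14.3,-1.5) to (15,-2) -- (23,-2) to (26,1);
\end{scope}
\draw[fill=white] (2.2,-0.4) rectangle (3.1,1.4); \node at (2.65,0.5) {\small $1$};
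\draw[fill=white] (11,3.6) rectangle (11.9,5.4); \node at (11.45,4.5) {\small $2$};
\draw[fill=white] (21,3.6) rectangle (21.9,5.4); \node at (21.45,4.5) {\small $3$};
\node at (11.4,2.65) {\scriptsize $a_1$}; \node at (11.4,1.6) {\scriptsize $b_1$};
\node at (11.4,0.65) {\scriptsize $a_2$}; \node at (11.4,-0.4) {\scriptsize $b_2$};
\node at (16,5.5) {\scriptsize $J$}; \node at (16,3.5) {\scriptsize $J'$};
\node at (22.3,-0.55) {\scriptsize $V$}; \node at (22.3,-2.5) {\scriptsize $W'$};
\node at (14.7,-0.65) {\scriptsize $W$};
\end{tikzpicture}
\caption{The knot $K$. Each thick curve stands for its $4$-copy. A box labeled $k$ stands for $k$ zigzags on the bundle passing through it.}
\label{fig:K}
\end{figure}

The thick strands form the $4$-copy of a single arc $\gamma$, which runs from $V$ to $W$ and crosses itself in step (7). Delete this $4$-copy and join its two ends directly. The result is the front $K_0$ consisting of steps (1), (2), and (9).

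In $K_0$, the right cusp joining $a_1$ to $a_2$ can be pulled back twice across $b_1$ by Reidemeister II moves. What remains is the $2$-copy of an arc, closed by a cusp at each end. So $K_0$ is the max-tb unknot, and in particular $K$ is a knot.

The interlaced order $a_1,b_1,a_2,b_2$ is the configuration that Breen singled out in \cite[\S7.1]{Bre} as the difficulty in removing the stabilization.

\begin{proposition}\label{prop:regular}
The knot $K$ is regularly slice.
\end{proposition}

\begin{proof}
Perform a Reidemeister I move on $\gamma$, with the swallowtail pointing up, on $V$ just before the crossing of step (7). Do the same on $W$ just after that crossing. The right cusp of the first swallowtail and the left cusp of the second face each other above the crossing.

Replace these two thick cusps by two parallel thick strands. The lower one reconnects the thin strands to form $K_0$. The upper one closes the rest of $\gamma$ into a Legendrian knot $\Theta$.

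Insert a $1$-handle at this place, through which $\Theta$ and the four strands of $K_0$ pass, and attach a $2$-handle along $\Theta$. The handles cancel, and by (W2) the knot $K_0$ becomes $K$.

Now ignore $\Theta$. The $1$-handle contains an entire vertical slice of $K_0$, and the part of $K_0$ to its right is one crossing and two right cusps. Pulling these through the handle shows that $K_0$ is the max-tb unknot in $S^1\times S^2$. Apply (W1).
\end{proof}

\subsection{Counting rulings}

\begin{proposition}\label{prop:ruling}
We have $\rho(K)\le1$.
\end{proposition}

\begin{proof}
After step (1) the potentials are $4,3,1,0$, so every graded ruling pairs $a_1$ with $a_2$. Pinch these strands there, and retract the finger to the left of the pinch. We obtain the link $K^\flat$ in which step (1) is replaced by two left cusps, and $\rho(K)=\rho(K^\flat)$.

The link $K^\flat$ has a component $K_a$ containing $a_1,a_2$ and a component $K_b$ containing $b_1,b_2$. Assign level $0$ to the thin strands. At level $\ell$, strands of $K_a$ have potential $\ell+3$ or $\ell+4$, and strands of $K_b$ have potential $\ell$ or $\ell+1$. A crossing between the components can therefore have degree $0$ only if the two levels differ by $2$, $3$, or $4$.

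At every crossing of $K^\flat$, the levels are equal, or differ by $1$ inside a thick cusp, or differ by at least $6$ where $J$ or $J'$ meets a thin strand. So no switch involves both components, and $\rho(K^\flat)\le\rho(K_a)\rho(K_b)$.

Consider $K_a$ alone, on a vertical line between steps (6) and (7). Its six strands have potentials $11,10,10,9,4,3$. Every graded ruling therefore pairs $a_1$ with $a_2$, and these strands are adjacent in $K_a$. Pinch them, and retract the resulting finger along $\gamma$. This leaves two standard unknots separated by a vertical line, so $\rho(K_a)=1$. The same argument applies to $K_b$, where the potentials are $8,7,7,6,1,0$.
\end{proof}

\subsection{The test algebra}

Let $S=\F[u^{\pm1},y]/(y^2)$, with $|u|=6$ and $|y|=-3$. Put
\[
B=\begin{pmatrix}\F&S\\0&S\end{pmatrix},\qquad
e=\begin{pmatrix}0&0\\0&1\end{pmatrix},\qquad
x=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad |x|=2.
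\]
We identify $S$ with the lower right corner of $B$, so that $e$ is the unit of $S$. Then $xe=x$, $Sx=0$, and $x^2=0$.

The element $\theta=xy$ has degree $-1$ and square zero, so $\partial b=\theta b+b\theta$ is a differential. If $b$ has diagonal entries $\lambda\in\F$ and $s\in S$, then $\partial b=\theta(s+\lambda e)$. The cycles are thus $\F\cdot1\oplus yS\oplus xS$, and the boundaries are $xyS$. Hence
\[
H_*(B)=\F\cdot1\ \oplus\ x\,\F[u^{\pm1}]\ \oplus\ y\,\F[u^{\pm1}].
\]
The last two summands lie in degrees congruent to $2$ and $3$ modulo $6$. So $B$ is a test algebra, with augmentation $\eta(b)=\lambda$.

\subsection{A sequence on $K$}

Since $\partial=[\theta,\,\cdot\,]$, a complex $P$ can be encoded by the matrix $D=\theta I+P$. The equation $\partial P=P^2$ becomes $D^2=0$, and gauge transformations act by conjugation. We write $D[Y,Y']$ for the block between two bundles, and $D_Y=D[Y,Y]$. Put
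\[
\cone(Y)=\begin{pmatrix}D_Y&I\\0&D_Y\end{pmatrix}.
\]

Two adjacent bundles may cross whenever the block between them is zero. If $Y$ lies above $Y'$, let $T(Y,Y';\beta)$ be the gauge transformation that differs from $I$ by $\beta$ in the $(Y,Y')$ block. It adds $\beta\cdot(\text{row }Y')$ to row $Y$, and it adds $(\text{column }Y)\cdot\beta$ to column $Y'$. We call $\beta$ \emph{closed} if $D_Y\beta=\beta D_{Y'}$. In that case $D[Y,Y']$ is unchanged.

The following lemma is in the spirit of the satellite constructions of \cite{NR}.

\begin{lemma}\label{lem:bundles}
The following steps are possible in a $B$-sequence.
\begin{enumerate}
\item[(a)] The $n$-copy of a cusp can create or remove a direct summand $\cone(Y)$, for any complex $Y$ on $n$ strands.
\item[(b)] If $Y$ is itself a cone, the copy of a cusp can create or remove a direct summand $Y\oplus Y$. A direct summand $Y$ can then pass through a zigzag unchanged.
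\item[(c)] Step (7) can be carried out so that $W$ inherits the row and column of $V$, and $(V,W')$ is a direct summand $\cone(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The lower left block of $\cone(Y)$ is zero, so the crossings leading to the shuffled order are allowed. In that order, $\left(\begin{smallmatrix}I&0\\P_Y&I\end{smallmatrix}\right)$ is a gauge transformation, where $P_Y=D_Y+\theta I$. It conjugates $\cone(Y)$ to $\left(\begin{smallmatrix}\theta I&I\\0&\theta I\end{smallmatrix}\right)$, which is a sum of copies of $N$.

(b) The matrix $h=\left(\begin{smallmatrix}0&0\\I&0\end{smallmatrix}\right)$ satisfies $D_Yh+hD_Y=I$. So $\left(\begin{smallmatrix}I&h\\0&I\end{smallmatrix}\right)$ conjugates $\cone(Y)$ to $Y\oplus Y$, and (a) applies. For a zigzag, create $Y\oplus Y$ below the given summand and remove the upper two copies.

(c) Create $\cone(V)$ on $(W,W')$ and apply $T(V,W;I)$. This copies the blocks above $V$ into column $W$, gives $D[V,W']=I$, and keeps $D[V,W]=0$. Cross $V$ with $W$ and apply $T(W,V;I)$. This clears $D[W,W']$ and the blocks above the diagonal in column $V$.
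\end{proof}

We now choose the complex carried by the thick strands. Put
\[
D_X=\begin{pmatrix}\theta&x\\0&\theta\end{pmatrix},\qquad
p=\begin{pmatrix}e\\y\end{pmatrix},\qquad q=\begin{pmatrix}e&0\end{pmatrix}.
\]
Then $D_X^2=0$, $D_Xp=0$, $qD_X=0$, and $qp=e$. Define
\[
D_V=\begin{pmatrix}D_X&I+pq\\0&D_X\end{pmatrix}
=\begin{pmatrix}\theta&x&1+e&0\\0&\theta&y&1\\0&0&\theta&x\\0&0&0&\theta\end{pmatrix}.
\]
This has square zero, and its entries have the correct degrees for a thick strand.

Let $\pi_1=\binom p0$ and $\pi_2=\binom0p$, and let $\iota_1=(q\ \ 0)$ and $\iota_2=(0\ \ q)$. Since $(I+pq)p=0$ and $q(I+pq)=0$, we have
\[
D_V\pi_k=0,\qquad \iota_kD_V=0,\qquad \iota_k\pi_k=e\qquad(k=1,2).
\]

\begin{proposition}\label{prop:map}
There is a DGA map $\A(K)\to B$ that is nonzero on $H_2$.
\end{proposition}

\begin{proof}
We construct a $B$-sequence.

\emph{Steps (1)--(3).} By Lemma~\ref{lem:bundles}(b), step (1) can produce $N\oplus N$. The crossings in step (2) are then allowed. In step (3), create $\cone(V)$ on $(J,J')$. The nonzero off-diagonal blocks are now
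\[
D[a_1,a_2]=D[b_1,b_2]=1,\qquad D[J,J']=I.
\]

\emph{Step (4).} Put $\beta=\pi_2u^2$ and $\alpha=xu^{-2}\iota_2$. Both are closed, and $\alpha\beta=x$. The third and fourth strands of $J'$ have potentials $13$ and $10$. So the nonzero entries $u^2$, $yu^2$, $xu^{-2}$ have the required degrees $12$, $9$, $-10$. Perform the following operations; the right column lists all blocks that change.
\[
\begin{array}{l|l}
T(J',b_1;\beta),\text{ then }J'\text{ crosses }b_1,a_2 & D[J,b_1]=D[J',b_2]=\beta\\
T(a_2,J';\alpha),\text{ then }J'\text{ crosses back} & D[a_1,J']=\alpha,\quad D[a_2,b_2]=x\\
T(J',b_1;\beta) & D[J,b_1]=D[J',b_2]=0,\quad D[a_1,b_1]=x\\
T(a_1,J;\alpha) & D[a_1,J']=0
\end{array}
\]
The result is the direct sum of $\cone(V)$ on $(J,J')$ and $\cone(X)$ on the bundles $X_1=(a_1,b_1)$ and $X_2=(a_2,b_2)$.

\emph{Step (5).} The crossings are allowed because the sum is direct. The zigzags are allowed by Lemma~\ref{lem:bundles}(b).

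\emph{Step (6).} Put $\beta'=\pi_1uq$ and $\alpha'=pu^{-1}\iota_1$. Both are closed, and $\alpha'\beta'=pq$. The first two strands of $J'$ now have potentials $10$ and $7$. So the nonzero entries $u$, $yu$, $u^{-1}$, $yu^{-1}$ have the required degrees $6$, $3$, $-6$, $-9$. Perform:
\[
\begin{array}{l|l}
T(J',X_1;\beta'),\text{ then }J'\text{ crosses }X_1 & D[J,X_1]=D[J',X_2]=\beta'\\
T(X_1,J';\alpha'),\text{ then }J'\text{ crosses back} & D[X_1,X_2]=I+pq,\quad D[J,J']=I+\beta'\alpha'
\end{array}
\]
The four thin strands now carry exactly $D_V$, the complex that we chose for the thick strands.

\emph{Steps (7)--(10).} Use Lemma~\ref{lem:bundles}(c) in step (7). In step (8), reverse the operations of step (6). This leaves $\cone(V)\oplus\cone(X)\oplus\cone(V)$. Lemma~\ref{lem:bundles}(a) removes $\cone(X)$ in step (9), and Lemma~\ref{lem:bundles}(b) completes step (10).

Let $\varphi$ be the map given by Lemma~\ref{lem:seq}. After step (5), the strands $a_1,b_1$ are adjacent. Their entry $c$ in the universal complex is therefore a cycle of degree $2$, and $[\varphi(c)]=[x]\neq0$.
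\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:regular}, $K$ is regularly slice, so any filling of $K$ is a disk. By Propositions~\ref{prop:ruling} and~\ref{prop:map} and Theorem~\ref{thm:obs}, $K$ is not decomposably slice.

To form the $n$-fold connected sum, place $n$ copies of the front side by side. Join the last cusp of each copy to the first cusp of the next, shifting potentials as needed. The sum bounds a boundary connected sum of regular disks, which is regular.

Each neck is a vertical slice with only two strands. Thus the sum has $\rho(K)^n\le1$ graded rulings. The $B$-sequences concatenate, since the complex at each neck is $N$. So Theorem~\ref{thm:obs} applies again.

Finally, $K$ has $\mathrm{tb}=-1$ and is not Legendrian isotopic to $U$, so it is smoothly knotted \cite{EF}. The connected sums are then distinguished by their Seifert genera.
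\end{proof}

\section{Decomposably slice does not imply strongly decomposably slice}\label{sec:strong}

\subsection{The knot}

We repeat the construction with nested strands in place of interlaced ones. In this section, a thick strand of level $\ell$ has potentials $\ell+1,\ell+4,\ell+3,\ell$. Define $K'$ as follows.
\begin{enumerate}
\item[(i)] Perform step (1). Then $b_1$ crosses $a_2$ and $a_1$, giving the order $b_1,a_1,a_2,b_2$.
\item[(ii)] A thick left cusp between $b_1$ and $a_1$ creates $J,J'$, of levels $7,6$.
\item[(iii)] $J'$ clasps $a_1$. Then $b_1$ crosses $J$ and $J'$. Then $J'$ clasps $X=(b_1,a_1)$.
\item[(iv)] Perform step (7) with $V=(b_1,a_1,a_2,b_2)$.
\item[(v)] Perform the mirror image of (iii).
\item[(vi)] The strand $b_1$ crosses $J$ and $J'$. Right cusps join $a_1$ to $a_2$, and then $b_1$ to $b_2$. Finish with step (10).
\end{enumerate}

Between (iii) and (iv), pinch $a_1$ with $a_2$, and then pinch $b_1$ with $b_2$ in the resulting gap. Retract the nested fingers along the thick arc. This leaves a three-component max-tb unlink, so $K'$ is decomposably slice.

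The proof of Proposition~\ref{prop:ruling} applies to $K'$, with the same levels and potentials, using the vertical line between (iii) and (iv). Hence $\rho(K')=1$.

\subsection{Two augmentations that agree on cycles}

Augmentations $\ve,\ve':\A\to\F$ are \emph{homotopic} if $\ve+\ve'=\kappa\partial$ for a linear map $\kappa:\A\to\F$ satisfying $\kappa(vw)=\kappa(v)\ve'(w)+\ve(v)\kappa(w)$.

\begin{proposition}\label{prop:pair}
The DGA $\A(K')$ has a graded augmentation $\ve$ and a $\Z/2$-graded augmentation $\ve'$ that agree on all cycles and are not homotopic.
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:seq} and~\ref{lem:bundles} remain valid with degrees taken modulo $2$ or ignored. Let $B'$ be the ungraded algebra of upper triangular $3\times3$ matrices over $\F$. Put
\[
x=E_{12},\quad y=E_{23},\quad \theta=xy,\quad f=E_{22},\quad e=E_{33},\qquad \partial=[\theta,\,\cdot\,].
\]
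Then $\partial b=(b_{11}+b_{33})\theta$. So the augmentations $\eta(b)=b_{11}$ and $\eta'(b)=b_{33}$ agree on cycles.

Define $D_X,p,q$ by the same formulas as before, and put
\[
D_V=\begin{pmatrix}\theta&x&0&1+e\\0&\theta&1+f&y\\0&0&\theta&0\\0&0&0&\theta\end{pmatrix},\qquad
\begin{aligned}
\pi_1&=(e,y,0,0)^{\mathsf T},&\iota_1&=(e,0,0,0),\\
\pi_2&=(0,0,f,0)^{\mathsf T},&\iota_2&=(0,0,f,0).
\end{aligned}
\]
Then $D_V^2=0$, $D_V\pi_k=0$, and $\iota_kD_V=0$. Also $\iota_1\pi_1=e$, $\iota_2\pi_2=f$, and $\iota_1\pi_2=\iota_2\pi_1=0$.

Begin a $B'$-sequence with $N\oplus N\oplus\cone(V)$, as before. In (iii), perform the following operations. Each matrix used is closed.
\[
\begin{array}{l|l}
T(J',a_1;\pi_2),\text{ then }J'\text{ crosses }a_1 & D[J,a_1]=D[J',a_2]=\pi_2\\
T(a_1,J';\iota_2),\text{ then }J'\text{ crosses back} & D[a_1,a_2]=1+f,\quad D[J,J']=I+\pi_2\iota_2\\
T(b_1,J;x\iota_2),\text{ then }b_1\text{ crosses }J,J' & D[b_1,a_1]=x\\
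T(J',X;\pi_1q),\text{ then }J'\text{ crosses }X & D[J,b_1]=D[J',b_2]=\pi_1\\
T(X,J';p\iota_1),\text{ then }J'\text{ crosses back} & D[b_1,b_2]=1+e,\quad D[a_1,b_2]=y,\\
 & D[J,J']=I+\pi_2\iota_2+(\pi_1+\pi_2y)\iota_1
\end{array}
\]
In the third row, $D[b_1,J']$ remains zero because $\iota_2(I+\pi_2\iota_2)=0$. The thin strands now carry $D_V$. Use Lemma~\ref{lem:bundles}(c) in (iv), reverse the table in (v), and close up by Lemma~\ref{lem:bundles}(b) in (vi).

Let $\varphi:\A(K')\to B'$ be the resulting map. Put $\ve=\eta\varphi$ and $\ve'=\eta'\varphi$. These agree on cycles.

Both $\eta(D_V)$ and $\eta'(D_V)$ are graded complexes. Under $\eta$, all five gauge transformations in the table become trivial. Under $\eta'$, their only nonzero off-diagonal entries join $b_1$ to the first strand of $J'$, and these potentials differ by $6$. By naturality in Lemma~\ref{lem:seq}, $\ve$ is graded and $\ve'$ is $\Z/2$-graded.

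Suppose $\kappa$ is a homotopy. Applying it to $\partial P=P^2$ gives
\[
\ve(P)\,(I+\kappa(P))=(I+\kappa(P))\,\ve'(P).
\]
Restricting to the bundle $V$, we find that $\eta(D_V)$ and $\eta'(D_V)$ are conjugate. But they have ranks $2$ and $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Two augmentations of a stabilization $\A\langle s,t\rangle$ are homotopic if and only if their restrictions to $\A$ are. Indeed, a homotopy on $\A$ extends by $\kappa(s)=0$ and $\kappa(t)=\ve(s)+\ve'(s)$. Augmentations can be restricted to $\A$, or pulled back along the projection $\A\langle s,t\rangle\to\A$, and both operations preserve agreement on cycles.

It follows that Proposition~\ref{prop:pair} holds for every front of $K'$. It also follows that, for every front of a max-tb unlink, all $\Z/2$-graded augmentations are homotopic. This is because the standard front has generators only in degree $1$, and so has just one such augmentation.

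Suppose that $K'$ is strongly decomposably slice. Choose a front with disjoint pinch sites leading to a max-tb unlink, and let $c_1,\dots,c_n$ be the cycles of Lemma~\ref{lem:pinch}. Take $\ve,\ve'$ for this front as in Proposition~\ref{prop:pair}.

The unique graded ruling of $K'$ comes from the unlink, so it pairs the strands at every site. Hence $\ve(c_j)=1$ for all $j$, and therefore $\ve'(c_j)=1$ as well. By Lemma~\ref{lem:pinch}, setting $r_j\mapsto0$ extends $\ve$ and $\ve'$ to $\Z/2$-graded augmentations of the unlink. These extensions are homotopic, so $\ve$ and $\ve'$ are homotopic. This is a contradiction.
\end{proof}

\section{Regularly cobordant implies once-stably decomposably cobordant}\label{sec:stab}

We use the following normal form of Breen. It is not needed in the earlier sections.

\begin{lemma}[{\cite[Theorem 1.8 and \S6.2]{Bre}}]\label{lem:normal}
Suppose there is a regular cobordism of genus $g$ from a knot $\Lambda_-$ to a knot $\Lambda_+$. Then there is a Weinstein diagram in geometrically canceling position, with attaching link $\Theta\subset Y=\#^nS^1\times S^2$, and a Legendrian knot $\Lambda_1\subset Y-\Theta$ with the following properties.
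\begin{enumerate}
\item Canceling the handles turns $\Lambda_1$ into $\Lambda_+$.
\item In $Y$, the knot $\Lambda_1$ is Legendrian isotopic to a knot $\Lambda_0$ obtained by $2g$ ambient surgeries from a copy of $\Lambda_-$ in a Darboux ball.
\end{enumerate}
\end{lemma}

The next lemma is a single-crossing version of \cite[Lemma 4.1]{Bre}. Treating one crossing at a time removes the need for a Seifert disk.

\begin{lemma}\label{lem:cross}
Suppose a generic Legendrian isotopy in $Y$ from $\Lambda$ to $\Lambda'$ crosses $\Theta$ once. Then, in $Y-\Theta$, one pinch and isotopies turn $S_\pm(\Lambda')$ into the union of $S_\pm(\Lambda)$ and an arbitrarily small max-tb unknot encircling $\Theta$.
\end{lemma}

\begin{proof}
At a generic crossing, the two tangent lines are distinct and the velocity is transverse to the contact plane. Choose coordinates $(x,y,z)$ there in which $\xi=\ker(dz-y\,dx)$ and $\Theta$ is the $x$-axis. The maps
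\[
(x,y,z)\mapsto(x,-y,-z)\qquad\text{and}\qquad (x,y,z)\mapsto(x+cy,\,y,\,z+cy^2/2)
\]
preserve $\xi$ and $\Theta$. Using them, we may assume that the moving front is a concave graph passing upward through the $x$-axis. Thus $\Lambda'$ differs from $\Lambda$ by a small bump above $\Theta$.

Put a zigzag on $\Lambda'$ just to the right of the bump. Stretch its left cusp beneath the bump until it lies further left than the bump. To the left of the bump, pinch the original strand with the middle strand of the zigzag.

This splits off a standard unknot containing the bump, which can be shrunk toward a point of $\Theta$. The remaining strand has one zigzag and lies below $\Theta$, so it belongs to the corresponding stabilization of $\Lambda$. Reflecting by $(x,y,z)\mapsto(-x,-y,z)$ treats the other sign of stabilization.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Apply Lemma~\ref{lem:normal}. We may take the Darboux ball to be disjoint from $\Theta$ and from the belt spheres of the $1$-handles. By general position, we may take the surgery arcs and their bands to be disjoint from $\Theta$. A generic isotopy from $\Lambda_0$ to $\Lambda_1$ crosses $\Theta$ a finite number $k$ of times.

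Start with $S_\pm(\Lambda_1)$, run the isotopy backward, and apply Lemma~\ref{lem:cross} at each crossing. The surface swept out by the isotopy meets $\Theta$ in finitely many points. So each new unknot can be moved along $\Theta$ into its own small ball, disjoint from that surface, the bands, the Darboux ball, and the belt spheres.

After $k$ pinches we reach $S_\pm(\Lambda_0)$ together with $k$ small unknots. Undoing the $2g$ surgeries gives $S_\pm(\Lambda_-)$ together with the same unknots.

All these moves take place outside a neighborhood of $\Theta$. They are therefore isotopies and pinches in the surgered manifold $S^3$, where the initial knot is $S_\pm(\Lambda_+)$. The final link misses the belt spheres, so the canceling handles can be erased. In $S^3$, this link is the split union of $S_\pm(\Lambda_-)$ and a $k$-component max-tb unlink.

Read upward, we have $k$ births and $k+2g$ surgeries. They form a decomposable cobordism of genus $g$ from $S_\pm(\Lambda_-)$ to $S_\pm(\Lambda_+)$.
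\end{proof}

\end{document}
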